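# Uniqueness and Oleĭnik-type decay of small bounded entropy solutions to 2×2 conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** For genuinely nonlinear 2×2 systems, Glimm and Lax constructed solutions with small $L^\infty$ data whose local total variation decays like $1/t$. We prove that these solutions are unique and depend Hölder continuously on the data, with no regularity assumption on the data. We then prove that every entropy solution of small amplitude obeys the same decay estimate, and is therefore the Glimm–Lax solution. We also show that small $C^\alpha$ weak solutions are unique for every $\alpha>0$.

## 1. Introduction

Consider
$$u_t+f(u)_x=0,\qquad 0<t<T,\quad x\in\mathbb R,\quad u\in\mathbb R^2 .$$
We assume that $f$ is smooth near $0$, that $Df(0)$ has eigenvalues $\lambda_1^0<\lambda_2^0$, and that both fields are genuinely nonlinear. We rescale time so that $|\lambda_i^0|<1/2$, and write $|u|=|u_1|+|u_2|$.

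Fix a small ball $\mathcal U$ about $0$. An *entropy solution* is a $\mathcal U$-valued function satisfying $\eta(u)_t+Q(u)_x\le0$ for every $C^2$ entropy pair with $\eta$ convex on $\mathcal U$. For locally BV weak solutions of small amplitude this is Lax's shock condition [Da].

Every bounded weak solution has a Lipschitz *potential* $U$, with $U_x=u$ and $U_t=-f(u)$. Its initial datum is $U_x(0,\cdot)$. Let $\mathcal G(\delta,M)$ be the class of entropy solutions such that
$$|u|\le\delta,\qquad \operatorname{TV}(u(t);I)\le\delta+M|I|/t\quad\text{for all $t>0$ and all intervals }I. \tag{1.1}$$

### Previous results

Oleĭnik's decay estimate gives $L^\infty\to BV$ regularization and uniqueness for convex scalar laws. Its extensions to general systems, by Bressan and Colombo [BC] and, with sources, by Goatin and Gosse [GG], require small total variation. So do the uniqueness theorems [BG1, BD]. Well-posedness in $L^\infty$ is known for special systems, such as those of Temple class [BG2]. For general 2×2 systems one has existence.

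**Theorem GL** ([GL, BCM]; stated in this form in [BMV]). *There is $C_0$ such that, for small $\rho$, every datum with $\|\bar u\|_\infty\le\rho$ has a global solution in $\mathcal G(C_0\sqrt\rho,C_0)$.*

Uniqueness of these solutions has been open since 1970. Bressan, Marconi and Vaidya [BMV] proved it under the faster decay $\operatorname{TV}(u(t))\le Ct^{\alpha-1}$, $\alpha>0$. Cheng, Faile and Krupa [CFK2] proved it in the class (1.1) for data in $W^{s,p}_{\rm loc}$, $s>0$, with smallness depending on $s$. General bounded data are their Open Problem 1.

Outside the class (1.1), Chen, Krupa and Vasseur [CKV] proved uniqueness for small BV data among solutions with a strong trace property. Talamini [Ta] proved that a weaker trace property always holds.

### New results

**Theorem 1.** *For all $M\ge1$ and $\epsilon\in(0,1)$ there are $\delta,C>0$ with the following property. Let $u,v\in\mathcal G(\delta,M)$ have potentials $U,\tilde U$, and let $V=\tilde U-U$. Then*
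$$|V(t,x)|\le C\,a^{1-\epsilon}(a+t)^\epsilon,\qquad a=\sup_{|y-x|\le3t}|V(0,y)|. \tag{1.2}$$
*If $J$ is an interval with $|J|\ge t$, and $J^*$ is its $3t$-neighbourhood, then*
$$\frac1{|J|}\int_J|v-u|(t)\,dx\le C\Big(\frac1{|J|}\int_{J^*}|v-u|(0)\,dx\Big)^{(1-\epsilon)/2}. \tag{1.3}$$
*In particular, Glimm–Lax solutions are unique for all small $L^\infty$ data.*

**Theorem 2.** *There are $\rho_0,C>0$ such that every entropy solution with $\|u\|_\infty\le\rho\le\rho_0$ belongs to $\mathcal G(C\sqrt\rho,C)$. Every sufficiently small $L^\infty$ datum has exactly one entropy solution with $\|u\|_\infty\le\rho_0$.*

**Corollary 3.** *For each $\alpha\in(0,1)$ there is $\rho>0$ such that every weak solution in $L^\infty(0,T;C^\alpha(\mathbb R))$ with $\|u\|_\infty\le\rho$ is the Glimm–Lax solution with the same datum.*

Corollary 3 was known for $\alpha>1/2$; the remaining range is part of Open Problem 2 of [CFK2]. For some fluxes it fails for merely continuous solutions [CVY].

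Theorem 2 uses the trace theorem of the preprint [Ta], stated in Section 7. Theorem 1 and Corollary 3 do not. On their smaller sets of data, [BMV, CFK2] obtain an $L^1$ exponent close to $1$, which is better than the one in (1.3).

### Method

In $L^1$, a solution may approach its datum arbitrarily slowly. Its potential, however, always approaches the initial potential at rate $t$. We construct a norm between these two topologies in which differences grow only by a factor $(t/s)^{o(1)}$ from time $s$ to time $t$, while a positive power of that rate survives. This gives Theorem 1.

For Theorem 2 we prove a fractional regularizing effect, and an $L^1$ estimate with constant $1+o(1)$ between a BV solution and an arbitrary entropy solution. Iteration over geometric time steps is taken from [BMV].

## 2. A normal form

We may assume $f(0)=0$ and $Df(0)=\operatorname{diag}(\lambda_1^0,\lambda_2^0)$. For $\beta\in\mathbb R^2$ make the bi-Lipschitz change of variables
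$$y=x+\beta\cdot U(t,x),\qquad \hat U(t,y)=U(t,x).$$
Then $\hat U$ is a potential for
$$\hat u=\frac{u}{1+\beta\cdot u},\qquad \hat f(\hat u)=f(u)-(\beta\cdot f(u))\,\hat u .$$
This is Wagner's Euler–Lagrange transformation [Wa]. Entropy pairs correspond through $\eta\,dx-Q\,dt=\hat\eta\,dy-\hat Q\,dt$, and $\hat\eta=\eta/(1+\beta\cdot u)$ is convex in $\hat u$ exactly when $\eta$ is convex in $u$.

Thus entropy solutions are preserved, and so is (1.1), up to constant factors. For two solutions of amplitude $\delta$ we have $V(t,x)=\hat V(t,y)+O(\delta|V(t,x)|)$. It therefore suffices to prove Theorem 2 for $\hat f$, and to prove (1.2) for $\hat f$ with $2t$ in place of $3t$.

For $j\ne i$, expansion gives
$$\hat f_i(u)=f_i(u)+\beta_j(\lambda_i^0-\lambda_j^0)u_1u_2+O(|u|^3).$$
Choosing $\beta$ and rescaling the components of $u$, we assume from now on that
$$\partial_1\partial_2f(0)=0,\qquad \partial_i^2f_i(0)=1 .$$
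The symmetry $u(t,x)\mapsto-u(t,-x)$ preserves this form and exchanges the families. We usually treat only the first family.

Let $A(u,v)=\int_0^1Df(u+r(v-u))\,dr$, with eigenvalues $\lambda_i(u,v)$ and left eigenvectors $l_1=(1,c_1)$, $l_2=(c_2,1)$. When $u=v$ we write only one argument. The first-order Taylor polynomials at the origin are
$$\lambda_i\sim\lambda_i^0+\tfrac12(u_i+v_i),\qquad c_1\sim{\rm const}\,(u_2+v_2),\qquad c_2\sim{\rm const}\,(u_1+v_1). \tag{2.1}$$
For small $u,h$ we also have
$$l_1(u)\cdot\big(f(u+h)-f(u)-\lambda_1(u)h\big)\ge\tfrac14h_1^2-Ch_2^2 . \tag{2.2}$$
Let $w_i=u_i+O(|u|^2)$ be Riemann coordinates, with $\nabla w_i$ parallel to $l_i$.

## 3. Front tracking

Unless stated otherwise, $C,c>0$ depend only on $f$. Fix a small $\kappa>0$ and take $\delta\ll\kappa$. The symbol $o(1)$ denotes a quantity tending to zero uniformly as $\delta\to0$.

Let $\mathcal D$ be the set of compactly supported $\bar u$ with
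$$|\bar u|\le\delta,\qquad\operatorname{TV}(\bar u;I)\le\delta+\kappa|I|\quad\text{for all intervals }I .$$
All statements about $\mathcal D$ remain valid if $\delta,\kappa$ are multiplied by a fixed numerical factor. We use this freely when cutting off data or approximating them by step functions.

On $0\le t\le1$ we use the algorithm of [Br, Ch. 7], with accuracy $\nu\to0$. Errors that vanish in this limit, for fixed data, are written $o_\nu(1)$. The strength of an $i$-front is $\sigma=[w_i]$, where $[g]=g^+-g^-$; shocks have $\sigma<0$. Its *nominal speed* is $s=\lambda_i(u^-,u^+)$. Non-physical fronts have speed $s=3/4$.

As in [CKV], we allow a shock to follow a Lipschitz curve with speed $s+\xi$, where $|\xi|\le\delta$. All other fronts have $\xi=0$. Multiple collisions are resolved by successive binary interactions at the same instant, until no adjacent fronts at that point are approaching.

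The a priori bounds in [Br] use only the interaction estimates and the fact that colliding fronts are approaching. They therefore apply here, in every trapezoid of determinacy with base of bounded length. We use the following facts.

**(F1)** There are finitely many fronts and interactions. Rarefaction fronts have strength at most $\nu$, and non-physical fronts have total strength at most $\nu$. Physical fronts satisfy $[f(u)]-s[u]=O(\nu|\sigma|)$. The amplitude, and the variation on unit intervals, are $O(\kappa)$.

**(F2)** At an interaction of $\sigma,\sigma'$, the signed strength of each physical family changes by $O(|\sigma\sigma'|(|\sigma|+|\sigma'|))$. This is Glimm's estimate in Riemann coordinates; see [BMV, Lemma 2.1]. The non-physical strength changes by $O(|\sigma\sigma'|)$. A family has several outgoing fronts only if it has no incoming front.

**(F3)** In a unit square, $\sum|\sigma\sigma'|\le C\kappa^2$, and the total cancellation between fronts of the same family and opposite signs is $O(\kappa)$.

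**(F4)** When $\xi\equiv0$, the approximations converge in $L^1$ to the standard semigroup solution $S_t\bar u$ [Br, Ch. 8].

**Lemma 3.1.** *For data in $\mathcal D$ and small $\nu$, every approximation satisfies $|u|\le C\delta$ and $\operatorname{TV}(u(t);I)\le C(\delta+\kappa|I|)$.*

*Proof.* Let $b=\delta+\sup|u|\le C\kappa$. All $i$-fronts have speed $\lambda_i^0+O(b)$. Tracing them backward and using (F2) and (F3), we get
$$\operatorname{TV}(u(t);I)\le C(\delta+\kappa|I|+\kappa b)\qquad(|I|\le1).$$
Take an interval of length $b/\sqrt\kappa$ moving with speed $\lambda_i^0$. The flux of $u_i$ through its ends is $O(b^2)$, and the Rankine–Hugoniot errors inside it total $O(\delta b+\nu)$. So the average of $u_i$ on it changes by $O(\sqrt\kappa\,b)$. Adding the variation on this interval gives $b\le C\delta+C\sqrt\kappa\,b$. Hence $b\le C\delta$. ∎

## 4. A Lipschitz estimate for potentials

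For scalar $q\in L^1$ put $\|q\|_w=\sup_I|\int_Iq|$, the supremum being over intervals. For vectors, norms are summed over the components.

**Proposition 4.1.** *If $\bar u,\bar v\in\mathcal D$ and $t\le1$, then $\|S_t\bar v-S_t\bar u\|_w\le C\|\bar v-\bar u\|_w$.*

*Proof.* Let $u,v$ be the solutions, let $U,\tilde U$ be their potentials vanishing at $-\infty$, and let $V=\tilde U-U$. Replacing both data by zero outside $[x-2,x+2]$ changes $V(t,x)$ by at most $\|\bar v-\bar u\|_w$. So we may assume that the total variations are $O(\kappa)$. We use approximations with $\xi\equiv0$.

**Step 1.** *From every point there is a backward curve $\gamma$, reaching $t=0$, and a function $\omega(t)$, such that*
$$|\omega|\le C\delta,\quad\operatorname{TV}(\omega)\le C\kappa,\quad\dot\gamma=\lambda_1(\omega),\quad\tfrac d{dt}U(t,\gamma)=\dot\gamma\,\omega-f(\omega).$$

In an approximation, call the interval between adjacent fronts a cell, and call 2-fronts and non-physical fronts fast. Move backward with speed $\lambda_1(\omega)$, where $\omega$ is the state in the current cell, using three rules.

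- On reaching a fast front, cross it. This crossing is from left to right.
- On reaching a 1-front, necessarily a rarefaction, follow it while keeping the same cell. The speed error is $O(\nu)$.
- If the cell shrinks to an interaction point, pass to the cell on the right of all the outgoing fronts.

The strength of the fast fronts to the left of the current cell increases by the strength of each fast front crossed. Its other changes total $O(\kappa)$, by (F2) and (F3). So the fast fronts crossed have total strength $O(\kappa)$.

A 1-front is crossed only inside a newly created fan, and such fans have total strength $O(\kappa^2)$. Thus $\operatorname{TV}(\omega)\le C\kappa$. In each cell $U_x=\omega$ and $U_t=-f(\omega)+O(\nu)$. The theorems of Helly and Arzelà–Ascoli now give the claim.

**Step 2.** *If $|\dot\gamma|\le1$ and $\operatorname{TV}(\dot\gamma)\le1$, then $\frac d{dt}U(t,\gamma(t))$ has variation $O(\kappa)$. The same holds for $\tilde U$.*

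By lower semicontinuity it suffices to consider an approximation and a polygonal $\gamma$ in general position. Then
$$\tfrac d{dt}U(t,\gamma)=\sum_{x_\alpha<\gamma}(\dot\gamma-s_\alpha)[u]_\alpha .$$
Compare this with $\Sigma=\sum_{x_\alpha<\gamma}(\dot\gamma-s_\alpha)|\sigma_\alpha|=O(\kappa)$. At an interaction, either sum changes by at most a constant times the sum of $|\sigma\sigma'|$ and the cancellation. These changes, together with those at corners of $\gamma$, total $O(\kappa)$.

When a front crosses $\gamma$, in either direction, $\Sigma$ *increases* by $|\dot\gamma-s_\alpha||\sigma_\alpha|$. Hence these increments also total $O(\kappa)$. They bound the remaining jumps of the first sum.

**Step 3.** Take $\gamma,\omega$ from Step 1, and set $X(t)=V(t,\gamma(t))$ and $h=v(t,\gamma(t)-)-\omega$. Then
$$\dot X=\lambda_1(\omega)h-f(\omega+h)+f(\omega).$$
The second component gives $|h_2|\le C|\dot X|+C\delta|h_1|$. By (2.2),
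$$l_1(\omega)\cdot\dot X\le C|\dot X|^2 .$$
Let $m=\sup_{[0,1]\times\mathbb R}|V|$. Integration by parts, with Steps 2 and 1 respectively, gives
$$\int_0^t|\dot X|^2\le C\kappa m,\qquad\int_0^tl_1(\omega)\cdot\dot X=X_1(t)-X_1(0)+O(\kappa m).$$
Thus $V_1(t,x)\le\|V_1(0)\|_\infty+C\kappa m$. Exchanging $u$ and $v$ bounds $-V_1$, and symmetry bounds $\pm V_2$. For small $\kappa$ we conclude that $m\le C\|V(0)\|_\infty$. ∎

## 5. Differences are almost transported

For two solutions or approximations put $q=v-u$ and $p_i=l_i(u,v)\cdot q=q_i+O(\delta|q|)$.

**Proposition 5.1.** *Let $\bar u,\bar v\in\mathcal D$ and $t\le1$.*

(a) *For $u=S_t\bar u$ and $v=S_t\bar v$ we have $\|q(t)\|_1\le2\|q(0)\|_1$. Moreover,*
$$\mu_i=\partial_tp_i+\partial_x\big(\lambda_i(u,v)p_i\big)$$
*is a measure on $(0,1)\times\mathbb R$ of mass at most $C\sqrt\delta\,\|q(0)\|_1$.*

(b) *Every approximation $\psi$ for the datum $\bar u$, with shifts $\xi$, satisfies*
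$$\|\psi(t)-S_t\bar u\|_1\le(1+C\sqrt\delta)\int_0^t\sum|\sigma\xi|+o_\nu(1).$$

*Proof.* We localize the functional of Bressan, Liu and Yang [BLY], using the averaged matrix as in [HL]. Let $u,v$ be two approximations. After an arbitrarily small translation, their fronts coincide only at a null set of times.

Put $\chi(y)=1-y$ for $0<y<1$, and $\chi=0$ elsewhere. Define
$$A_1=\sum_{\text{2-fronts}}|\sigma_\alpha|\chi(x-x_\alpha),\qquad A_2=\sum_{\text{1-fronts}}|\sigma_\alpha|\chi(x_\alpha-x),$$
$$B_i^\pm=\sum_{i\text{-fronts of }u}|\sigma_\alpha|\chi\Big(\pm\frac{x_\alpha-x}\delta\Big)+\sum_{i\text{-fronts of }v}|\sigma_\alpha|\chi\Big(\pm\frac{x-x_\alpha}\delta\Big).$$
Let $R=\sum|\sigma\sigma'|(2-|x-x_m|)_+$, summed over past interaction points $(t_m,x_m)$. Set
$$W_i=1+\sqrt\delta\,\big(A_i+\delta^{-1}B_i^{\operatorname{sgn}p_i}-C_1R\big),\qquad\Phi=\sum_i\int W_i|p_i|\,dx .$$

By Lemma 3.1 and (F3), $W_i=1+O(\sqrt\delta)$. By (F2), the weights do not increase at interactions if $C_1$ is large. Away from fronts, $(\partial_t+\lambda_i(u,v)\partial_x)W_i=O(\sqrt\delta)$, because all speeds of one family differ by $O(\delta)$. Writing $G_i=(\lambda_i(u,v)-s)p_i$ at each front, we obtain
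$$\dot\Phi\le C\sqrt\delta\,\Phi+\sum_{\rm fronts}\sum_i\big(T_i-\xi\,[W_i|p_i|]\big),\qquad T_i=[W_i\operatorname{sgn}(p_i)G_i].$$

At a non-physical front, $T_i$ and $[G_i]$ are $O(|\sigma|)$. By symmetry it remains to consider a 1-front of $u$. There $[p_1]=-(1+O(\delta))\sigma$ and $[p_2]=O(\delta|\sigma|)$. If $p_i$ keeps its sign, then $|[W_i]|\le\delta^{-1/2}|\sigma|$. Since $|p_i|\le C\delta$, in all cases
$$\sum_i\big|[W_i|p_i|]\big|\le(1+C\sqrt\delta)|\sigma| .$$

Put
$$d=|p_1^-p_1^+|,\qquad\tau=|p_2^-|+|p_2^+|,\qquad e=|\sigma|(d+\delta\tau+\nu).$$
Since $s=\lambda_1(u^-,u^+)$, (2.1) gives $\lambda_1(u^\pm,v)-s=\frac12(1+O(\delta))p_1^\mp+O(\delta\tau)$. Hence
$$G_1^\pm=\tfrac12(1+O(\delta))p_1^-p_1^++O(\delta\tau|p_1^\pm|). \tag{5.1}$$

Now $G_i=l_i\cdot F$, where $F=f(v)-f(u)-sq$ satisfies $[F]=O(\nu|\sigma|)$. By (5.1), $F_1=O(d+\delta\tau)$ and $F_2=O(d+\tau)$. The normal form (2.1) gives $[c_1]=O(\delta|\sigma|)$ and $[c_2]=O(|\sigma|)$. Therefore
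$$|[G_1]|+|[G_2]|\le Ce. \tag{5.2}$$

*The term $T_2$.* Here $\operatorname{sgn}(p_2)G_2=|G_2|\ge c|p_2|$. If $p_2$ keeps its sign, $W_2$ drops by $\sqrt\delta|\sigma|$ across the front. Otherwise $|G_2^-|+|G_2^+|\le Ce$ by (5.2). In both cases
$$T_2\le-c\sqrt\delta\,|\sigma|\tau+Ce .$$

*The term $T_1$.* We claim that $T_1\le-c\delta^{-1/2}|\sigma|d+Ce$.

If $p_1^-p_1^+>0$, then $W_1\operatorname{sgn}p_1$ drops by $\delta^{-1/2}|\sigma|$, and the claim follows from (5.1) and (5.2).

Otherwise $|p_1^\pm|\le2|\sigma|$, so $G_1^\pm=-\frac12(1+O(\delta))d+O(e)$. At a shock, $p_1^-\le0\le p_1^+$, and so
$$T_1=W_1^+G_1^++W_1^-G_1^-\le-d/2+Ce .$$
This suffices because $|\sigma|\le C\delta$. At a rarefaction, $d\le4\nu|\sigma|\le4e$, and the claim again holds.

For small $\delta$ the negative terms absorb the errors:
$$\dot\Phi+c\delta^{-1/2}\sum e\le C\sqrt\delta\,\Phi+(1+C\sqrt\delta)\sum|\sigma\xi|+o_\nu(1).$$
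Gronwall's lemma gives (b) and the $L^1$ bound in (a). When $\xi\equiv0$, the approximate measure $\mu_i$ has mass $\int\sum|[G_i]|\,dt$. Estimate (5.2) and lower semicontinuity complete the proof. ∎

## 6. An intermediate norm and the proof of Theorem 1

For scalar $q\in L^1$ and real $n>0$ let
$$K(n,q)=\sup\Big\{\int\varphi q:\ \varphi\text{ a compactly supported step function},\ |\varphi|\le1,\ \operatorname{TV}(\varphi)\le2n\Big\}.$$
This is a dual form of Peetre's $K$-functional. It is a seminorm in $q$, and it is concave and nondecreasing in $n$. Moreover,
$$\min(n,1)\|q\|_w\le K(n,q)\le\min(n\|q\|_w,\|q\|_1).$$
For $0<\theta<1$ define
$$\|q\|_\theta=\theta(1-\theta)\int_0^\infty n^{\theta-2}K(n,q)\,dn .$$
With $\min(na,b)$ in place of $K$, this expression equals $a^{1-\theta}b^\theta$. Hence
$$\|q\|_w\le\|q\|_\theta\le\|q\|_w^{1-\theta}\|q\|_1^\theta . \tag{6.1}$$
Also $\|q1_J\|_\theta\le\|q\|_\theta$ for intervals $J$, because $\operatorname{TV}(\varphi1_J)\le\operatorname{TV}(\varphi)$.

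**Lemma 6.1.** *For $q(t)=S_t\bar v-S_t\bar u$, with $\bar u,\bar v\in\mathcal D$ and $t\le1$,*
$$K(n,q_i(t))\le K(n,q_i(0))+C\min\big(n\|q(0)\|_w,\ \sqrt\delta\,\|q(0)\|_1\big).$$

*Proof.* The first bound is Proposition 4.1. For the second, let $\lambda=\lambda_i(u,v)$, taken right-continuous in $x$. We use minimal backward characteristics, following [Da]. Put
$$\lambda^h(t,x)=\sup_y\big(\lambda(t,y)-|x-y|/h\big).$$
The backward solutions of $\dot\gamma^h=\lambda^h(t,\gamma^h)$ from a given point increase, as $h\downarrow0$, to a curve $\gamma$ of speed $\lambda_i^0+O(\delta)$. Curves from different points at the same time stay weakly ordered.

For almost every time, each of $u,v$ is continuous at $\gamma$ or has an admissible $i$-shock there. By (2.1), $\lambda(t,\gamma-)\ge\lambda(t,\gamma+)$. Since $\gamma^h\uparrow\gamma$, it follows that $\lambda^h(t,\gamma^h)\to\lambda(t,\gamma-)$. Thus $\dot\gamma=\lambda(t,\gamma-)$, and the flux of $p_i$ through $\gamma$ vanishes on its left side.

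Take a test function $\varphi$ for $K$ at time $t$ and move its jumps backward along these curves. Neither its supremum norm nor its variation increases, and
$$\Big|\int\varphi p_i\,(t)-\int\varphi p_i\,(0)\Big|\le\|\mu_i\| .$$
Now use Proposition 5.1(a) and $p_i=q_i+O(\delta|q|)$. ∎

To pass from this to $\|\cdot\|_\theta$, we need a decomposition that loses no constant and creates no variation.

**Lemma 6.2.** *Let $q$ be a compactly supported scalar step function. There are step functions $q=q^0,q^1,\dots,q^N=0$, whose values and jumps are no larger in modulus than those of $q$, such that the differences $g^j=q^j-q^{j+1}$ satisfy*
$$\sum_j\|g^j\|_w^{1-\theta}\|g^j\|_1^\theta\le\|q\|_\theta .$$

*Proof.* At stage $j$ we have $n_j$ consecutive intervals covering the support of $q^j$, on which $q^j$ is alternately nonnegative and nonpositive. Let $a_j\ge0$ be the least of the masses $\int_I|q^j|$.

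On each interval, multiply $q^j$ by a constant in $[0,1]$ that lowers its mass by $a_j$. This defines $q^{j+1}$ and increases no jump. Choose an interval whose mass is now zero. Delete it if it is first or last; otherwise merge it with its two neighbours. Then $n_{j+1}<n_j$, and
$$\|g^j\|_w=a_j,\qquad\|g^j\|_1=n_ja_j .$$

Let $\varphi_j$ equal the assigned sign on each interval of stage $j$, and zero elsewhere. Then $\operatorname{TV}(\varphi_j)=2n_j$.

For $k\ge j$ we have $\int\varphi_jg^k=n_ka_k$. For $k<j$, each interval of stage $j$ is a union of an odd number of intervals of stage $k$, the first and last having its sign. So $\int\varphi_jg^k=n_ja_k$. Consequently
$$K(n,q)\ge\sum_ka_k\min(n,n_k)$$
at each $n=n_j$. By concavity and monotonicity this holds for all $n>0$. Integrate in $n$. ∎

**Proposition 6.3.** *For $\bar u,\bar v\in\mathcal D$ and $t\le1$,*
$$\|S_t\bar v-S_t\bar u\|_\theta\le(1+C\delta^{\theta/2})\|\bar v-\bar u\|_\theta .$$

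*Proof.* By $L^1$ continuity we may take step data. Apply Lemma 6.2 to both components of $q=\bar v-\bar u$. Join $\bar u$ to $\bar v$ through the data $\bar u+(q_1^j,0)$, and then through $\bar u+(q_1,q_2^j)$. All of these lie in $\mathcal D$, up to a factor $3$ in the parameters.

Consecutive data differ by some $g^j$ in one component. By Lemma 6.1 and (6.1), the corresponding solutions differ in $\|\cdot\|_\theta$ by at most
$$(1+C\delta^{\theta/2})\|g^j\|_w^{1-\theta}\|g^j\|_1^\theta .$$
Sum over the chain. ∎

### Proof of Theorem 1

Constants may now depend on $M$ and $\epsilon$. For an interval $J$, let $J_r$ be $J$ shortened by $r$ at both ends.

At time $s>0$, rescale space and time by $\ell=\kappa s/M$. By (1.1), $u(s)1_J$ and $v(s)1_J$ become elements of $\mathcal D$. In the trapezoid over $J$, for one rescaled time unit, the solutions are given by $S$. This is local uniqueness for BV solutions; compare [BD]. It is also a special case of Proposition 7.2 below, whose proof does not use this section and needs no trace theorem for BV solutions.

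Thus $q=v-u$ satisfies
$$\|q(s+r)1_{J_r}\|_\theta\le(1+C\delta^{\theta/2})\|q(s)1_J\|_\theta,\qquad0\le r\le\kappa s/M .$$
Take $\theta=\epsilon/2$, and take $\delta$ so small that $1+C\delta^{\theta/2}\le(1+\kappa/M)^{\epsilon/2}$.

Let $a>0$ bound $|V(0,\cdot)|$ on $[x-2t,x+2t]$. Then $|V(s,\cdot)|\le a+Cs$ there. This proves (1.2) if $a\ge t$. Otherwise iterate from time $a$ to time $r\in[a,t]$ and use (6.1):
$$\|q(r)1_{[x,x+r]}\|_w\le C(r/a)^{\epsilon/2}a^{1-\theta}r^\theta=Ca^{1-\epsilon}r^\epsilon . \tag{6.2}$$

Let $m(r)$ be the average of $V(r,\cdot)$ on $[x,x+r]$. Then
$$r\,m'(r)=V(r,x+r)-m(r)-\int_x^{x+r}A(u,v)q\,dy .$$
By (1.1), $A(u,v)$ has variation $O(1)$ on this interval. Integration by parts and (6.2) give $|m'(r)|\le Ca^{1-\epsilon}r^{\epsilon-1}$. Since $|m(a)|\le Ca$, integrating in $r$ and using (6.2) once more proves (1.2). The case $a=0$ follows by letting $a\downarrow0$.

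We deduce (1.3) in the original variables. Let $|I|=t$ and $b=\|q(0)\|_{L^1(I^*)}\le Ct$. Normalize $V(0,\cdot)$ to vanish at a point of $I$. Integration by parts, (1.1) and (1.2) give
$$\int_I|q(t)|^2\le C\sup_I|V(t)|\le Ct\,(b/t)^{1-\epsilon}.$$
Cover $J$ by such intervals and apply the Cauchy–Schwarz and Jensen inequalities. ∎

### Proof of Corollary 3

Mollifying the equation in $x$ shows that $u$ is also $C^\alpha$ in time. Fix $\epsilon\le1/2$ with $(1+\alpha/2)(1-\epsilon)>1$. Let $t=Nh$ and $t_k=kh$. Let $U^k$ be the potential of the Glimm–Lax solution starting at time $t_k$, with $U^k(t_k)=U(t_k)$.

Within distance $O(h)$ of $(t_k,x)$, the function $U$ differs by $O(h^{1+\alpha})$ from a potential of the constant solution $u(t_k,x)$. Comparing $U^k$ with this potential by (1.2) gives
$$\|U^k(t_{k+1})-U^{k+1}(t_{k+1})\|_\infty\le Ch^{1+\alpha/2}.$$
Apply (1.2) again, from time $t_{k+1}$, and sum over $k$:
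$$\|U^0(t)-U(t)\|_\infty\le CNh^{(1+\alpha/2)(1-\epsilon)}\to0 .\qquad∎$$

If (1.2) held with $\epsilon=0$, this argument would apply to continuous periodic weak solutions. By [CVY], the loss $\epsilon$ therefore cannot be removed for all fluxes.

## 7. Arbitrary entropy solutions

We use the following result.

**Trace theorem** (Talamini [Ta]). *Suppose the system is genuinely nonlinear on a rectangle in Riemann coordinates, on which $\sup\lambda_1<\inf\lambda_2$. Let $v$ be a weak solution with values there, whose entropy production is a Radon measure for every $C^2$ entropy pair. Then, on every Lipschitz curve $x=\gamma(t)$, the functions $v(t,\gamma(t)\pm y)$ have essential limits $v^\pm$ in $L^1(dt)$ as $y\downarrow0$.*

Near $0$ there is a uniformly convex entropy $\eta_0$, with flux $Q_0$ [Da]. For every $C^2$ entropy $\eta$, both $C\|\eta\|_{C^2}\eta_0\pm\eta$ are convex. So an entropy solution satisfies
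$$|\eta(v)_t+Q(v)_x|\le C\|\eta\|_{C^2}\,\mu,\qquad\mu=-\eta_0(v)_t-Q_0(v)_x\ge0, \tag{7.1}$$
and the trace theorem applies. The traces satisfy the Rankine–Hugoniot and entropy conditions almost everywhere.

We also use the entropies of Perthame and Tzavaras ([PT]; see also [Ta, §2]). These are entropy pairs $(\Theta_i,\Xi_i)(\zeta,v)$, smooth in the parameter $\zeta$ and in $v$, with $\Theta_i(0,0)=1$ and $\Xi_i=\lambda_i\Theta_i$ on $\{w_i=\zeta\}$. The last identity makes
$$\int^{w_i(v)}g(\zeta)\,(\Theta_i,\Xi_i)(\zeta,v)\,d\zeta$$
an entropy pair for every continuous $g$. It also gives $\partial_{w_i}(\Xi_i/\Theta_i)=0$ on $\{w_i=\zeta\}$. Writing $\tilde\lambda_1$ for $\lambda_1$ as a function of the Riemann coordinates, we have
$$\Xi_1/\Theta_1=\tilde\lambda_1(\zeta,w_2(v))+O(|w_1(v)-\zeta|^2),\qquad\nabla\tilde\lambda_1=(1,0)+O(\delta). \tag{7.2}$$

### Fractional regularity

**Proposition 7.1.** *If $v$ is an entropy solution with $|v|\le\delta$, and $0\le\phi\in C_c^\infty((0,T)\times\mathbb R)$, then*
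$$\iint\phi\,|v(t,x+h)-v(t,x)|^4\,dx\,dt\le C_\phi|h|\qquad(|h|\le1).$$

*Proof.* We adapt the scalar interaction estimate of Golse and Perthame [GP]. Define
$$E(u,u')=\iint_{w_1(u')<\zeta'<\zeta<w_1(u)}(\zeta-\zeta')\,\Theta_1(\zeta,u)\,\Theta_1(\zeta',u')\,d\zeta\,d\zeta' .$$
This is $(w_1(u)-w_1(u'))_+^3$ times a smooth function. It is a $C^2$ entropy in each variable. The fluxes $Q,Q'$ are obtained by replacing the corresponding factor $\Theta_1$ by $\Xi_1$. By (7.2),
$$B:=Q-Q'=\tfrac1{12}\big(w_1(u)-w_1(u')\big)_+^4+O(\delta|u-u'|^4).$$

Evaluate at $u=v(t,x)$, $u'=v(t,y)$. Doubling the time variable in (7.1), as in Kruzhkov's argument, gives
$$|\partial_tE+\partial_xQ+\partial_yQ'|\le C\big(\mu(dt,dx)\,dy+\mu(dt,dy)\,dx\big).$$
Test against $\phi(t,x)$ times approximations of the indicator that $y$ lies between $x$ and $x+h$. The boundary term at $y=x$ vanishes, since $B(u,u)=0$ and translations are continuous in $L^1_{\rm loc}$. We get
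$$\iint\phi\,B(v(t,x),v(t,x+h))=O(|h|).$$
Using $-h$ and translating gives the same bound with the arguments of $B$ exchanged. Add these two bounds and the two for the second family. For small $\delta$, the resulting integrand is at least $c\phi|v(t,x+h)-v(t,x)|^4$. ∎

### Comparison with a BV solution

**Proposition 7.2.** *Let $v$ be an entropy solution with $|v|\le\delta$, defined for times near $[0,t_1]$, where $t_1\le1$. Suppose that $0$ and $t_1$ are Lebesgue points of $t\mapsto v(t)\in L^1_{\rm loc}$. Then, for $\bar u\in\mathcal D$ and every bounded interval $J$,*
$$\|v(t_1)-S_{t_1}\bar u\|_{L^1(J_{t_1})}\le(1+o(1))\|v(0)-\bar u\|_{L^1(J)} .$$

Shifting the shocks of an approximation comes from [CKV], and estimating the cost of the shifts in $L^1$ comes from [CFK1]. Here we use Kruzhkov-type entropies, whose decrease pays that cost with a constant close to one.

*Proof.* **Step 1: entropies and curves.** Put
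$$k_i(v,u)=\Big|\int_{w_i(u)}^{w_i(v)}\Theta_i(\zeta,v)\,d\zeta\Big| .$$
Its flux is the integral of $\Xi_i$ over the same interval, positively oriented. Let
$$\eta_0(v|u)=\eta_0(v)-\eta_0(u)-\nabla\eta_0(u)\cdot(v-u)$$
be the relative entropy, with flux $Q_0(v)-Q_0(u)-\nabla\eta_0(u)\cdot(f(v)-f(u))$.

Since $k_i$ is the modulus of a smooth function, $k_i+C\eta_0$ is convex in $v$. Averaging over the level $w_i(u)$ approximates it by smooth convex entropies, so it satisfies the entropy inequality. Below, $\Gamma$ is a large constant depending only on $f$.

Suppose $(\eta,Q)$ satisfies the entropy inequality and $\eta\ge1$. Then from every point there starts a Lipschitz curve with
$$(Q/\eta)(v^+)\le\dot x\le(Q/\eta)(v^-)\quad\text{a.e.} \tag{7.3}$$
To see this, mollify $\eta(v),Q(v)$ to $\eta_h,Q_h$ and solve $\dot x=Q_h/\eta_h$. The field $(\eta_h,Q_h)$, multiplied by the indicator of either side of this curve, has nonpositive divergence. This property passes to a uniform limit of the curves. On the limit curve it gives (7.3).

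**Step 2: the shifts.** We construct an approximation $\psi$ for the datum $\bar u$. For a 1-front with states $u^\pm$, let
$$w^*=\tfrac12\big(w_1(u^-)+w_1(u^+)\big),$$
and let $u^*$ have Riemann coordinates $(w^*,w_2(u^-))$. Inside the trapezoid $\{x\in J_t\}$, move each 1-shock, until its next interaction, along a curve (7.3) for
$$\eta=1+L\big(k_1(\cdot,u^*)+\Gamma\eta_0(\cdot|u^*)\big),\qquad L=\delta^{-1/8},$$
where the constant $1$ is given the flux $s$. Treat 2-shocks symmetrically. Outside the trapezoid take $\xi=0$.

By induction over the interactions, Lemma 3.1 applies and $|\xi|\le CL\delta^2\le\delta$. In particular, along a 1-front the traces $v^\pm$ are equal or form an admissible 1-shock. Put
$$y^\pm=w_1(v^\pm)-w^*,\qquad Y=|y^-|+|y^+|+|\sigma|,\qquad Z=|w_2(v^-)-w_2(u^-)| .$$
Then $Y,Z\le C\delta$, $[w_2(\psi)]=O(|\sigma|^3)$ and $[w_2(v)]=O(Y^3)$.

Let $\mathcal K_i(v,u)$ and $\mathcal H(v,u)$ denote flux minus $\dot x$ times density, for $k_i$ and $\eta_0(\cdot|\cdot)$ respectively. Since $s=\lambda_1(u^*)+O(\sigma^2)$, (7.2) gives, for $v=v^\pm$ and $|r|\le Y$,
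$$(\Xi_1-\dot x\Theta_1)(w^*+r,v)=\vartheta\,(mr-\xi)+O(Y^2+\delta Z+\delta|\xi|). \tag{7.4}$$
Here $\vartheta,m=1+O(\delta)$ do not depend on $r$. Direct differentiation gives
$$\frac{\partial\mathcal H}{\partial w_1(v)}=(\lambda_1(v)-\dot x)\,O(|v-u|),\qquad
\frac{\partial\mathcal H}{\partial w_1(u)}=-g\,l_1(u)\cdot\big(f(v)-f(u)-\dot x(v-u)\big), \tag{7.5}$$
with $c\le g\le C$. The second formula uses the symmetry of $D^2\eta_0\,Df$. When $w_1(v)=w_1(u)$, the function $\mathcal H$ is $(w_2(v)-w_2(u))^2$ times a smooth function.

These facts, used with $s$ in place of $\dot x$, yield
$$(Q/\eta)(v^\pm)-s=L\big(\tfrac12y^\pm|y^\pm|+o(1)Y^2+O(Z^2)\big),\qquad|\xi|\le CL(Y^2+Z^2). \tag{7.6}$$

**Step 3: the functional.** Let $W_i=1+\sqrt\delta(A_i-C_1R)$, with $A_i,R$ formed from $\psi$ as in Section 5. Put
$$\mathcal E(t)=\int_{J_t}\Big(\sum_iW_ik_i(v,\psi)+\Gamma\eta_0(v|\psi)\Big)dx=(1+o(1))\|v-\psi\|_{L^1(J_t)} .$$
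The weights do not increase at interactions, and their derivatives between fronts are $O(\sqrt\delta)$. Each flux is bounded in modulus by its density, so nothing enters through the sides of the trapezoid. The entropy inequalities give, in distributions,
$$\dot{\mathcal E}\le C\sqrt\delta\,\mathcal E+\sum_{\text{fronts in }J_t}P,\qquad P=[W_1\mathcal K_1+W_2\mathcal K_2+\Gamma\mathcal H].$$
The jump is taken between $(v^-,u^-)$ and $(v^+,u^+)$. We claim that
$$P\le\begin{cases}C|\sigma|&\text{at non-physical fronts},\\ C\nu|\sigma|&\text{at rarefactions},\\-(1-o(1))|\sigma\xi|&\text{at shocks}.\end{cases} \tag{7.7}$$
Given this claim,
$$\mathcal E(t_1)+\int_0^{t_1}\sum|\sigma\xi|\le(1+o(1))\mathcal E(0)+o_\nu(1).$$
Proposition 5.1(b) and the triangle inequality then finish the proof.

**Step 4: reduction to one trace.** By the entropy inequality across a front, replacing $v^+$ by $v^-$ can only increase $P$. This proves (7.7) for non-physical fronts. The same replacement can only increase $P'=[W_2\mathcal K_2+\Gamma\mathcal H]$.

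Across a 1-front, $W_1$ is continuous, $W_2$ drops by $\sqrt\delta|\sigma|$, and $\mathcal K_2(v^-,u^-)\ge cZ$.

At a rarefaction, $\xi=0$ and $[w_2(\psi)]=0$, and we may assume $v^+=v^-$. Equations (7.4), (7.5) and (2.2) give
$$P\le C\sigma(\sigma+Y^2+\delta Z)-c\sqrt\delta\,\sigma Z+\Gamma\sigma(-cY^2+CZ^2+C\sigma),$$
with $C,c$ independent of $\Gamma$. Choosing $\Gamma$ large, and then $\delta$ small, proves (7.7) here.

At a shock, the replacement and (7.5) give
$$P'\le-c\sqrt\delta|\sigma|Z+C|\sigma|(Y^2+\delta|\xi|). \tag{7.8}$$
After the replacement, $[\mathcal K_1]$ is the integral over $|r|\le|\sigma|/2$ of $\operatorname{sgn}(y^--r)$ times (7.4). Therefore
$$P\le-(1+o(1))D-c\sqrt\delta|\sigma|Z+C|\sigma|(Y^2+\delta|\xi|), \tag{7.9}$$
where
$$D=m\big(\tfrac14\sigma^2-\hat y^2\big)+2\hat y\xi$$
and $\hat y$ is $y^-$ truncated to $[-|\sigma|/2,|\sigma|/2]$.

**Step 5: shocks.** If $Z\ge\delta^{-3/4}Y^2$, then (7.6) gives $Y^2+|\xi|=o(1)\sqrt\delta Z$. Since $D\ge-|\sigma\xi|$, (7.7) follows from (7.9).

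Assume from now on that $Z\le\delta^{-3/4}Y^2$. Then $Z=o(1)Y$ and $|\xi|\le CLY^2=o(1)Y$.

*Case 1: $v^-=v^+$.* Write $y=y^\pm$. By (7.3) and (7.6),
$$\xi=L\big(\tfrac12y|y|+o(1)Y^2\big).$$
If $|y|\le|\sigma|/4$, then $D\ge c\sigma^2$. This dominates $|\sigma|(Y^2+|\xi|)=O(L|\sigma|^3)$.

If $|y|>|\sigma|/4$, then $\xi$ has the sign of $y$, and $Y^2=o(1)|\xi|$. Also
$$D-|\sigma\xi|=\big(\tfrac12|\sigma|-|\hat y|\big)\Big(m\big(\tfrac12|\sigma|+|\hat y|\big)-2|\xi|\Big)\ge0,$$
because $\xi=o(1)|\sigma|$ whenever the first factor is nonzero. In both situations (7.9) gives (7.7).

*Case 2: $v^\pm$ form a 1-shock of strength $\sigma'<0$.* Put $a^\pm=w_1(v^\pm)-w_1(u^\pm)$ and $a=|a^-|+|a^+|\le Y$. The two shocks have Rankine–Hugoniot speeds $\dot x$ and $s$, so (2.1) gives
$$\xi=\tfrac12(a^-+a^+)+O(\delta(a+Z)). \tag{7.10}$$
Hence $y^-+y^+=a^-+a^+=o(1)Y$. It follows that
$$y^\pm=\mp\tfrac12|\sigma'|+o(1)Y,\qquad Y=(1+o(1))(|\sigma|+|\sigma'|).$$
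Integrating (7.4) over the interval between $\mp|\sigma|/2$ and $y^\pm$ gives $\mathcal K_1(v^\pm,u^\pm)=\mp(\frac14+o(1))|a^\pm|Y$. Thus
$$[W_1\mathcal K_1]=-(\tfrac14+o(1))\,aY. \tag{7.11}$$

If $a\ge\sqrt\delta\,Y$, this is at most $-c\sqrt\delta\,Y^2$. On the other hand, (7.8) gives $P'+|\sigma\xi|\le CLY^3\le C\delta^{7/8}Y^2$. So (7.7) holds.

If $a<\sqrt\delta\,Y$, then $|\sigma'-\sigma|\le a$ gives $Y=(2+o(1))|\sigma|$. Put $b^\pm=w_2(v^\pm)-w_2(u^\pm)$, so that $|b^-|=Z$. Across a 1-shock, $[w_2]$ is the cube of the strength times a smooth function. Therefore
$$b^+-b^-=O(\sigma^2(a+Z)).$$
Write $\mathcal K_2(v^\pm,u^\pm)=|b^\pm|g^\pm$, where $g^\pm\ge c$ is an average of $\Xi_2-\dot x\Theta_2$. Since
$$\partial_{w_1}(\Xi_2-\dot x\Theta_2)=(\lambda_1-\dot x)\,\partial_{w_1}\Theta_2=O(\delta),$$
we have $[g]=O(\delta|\sigma|)$.

By (7.5), replacing $w_1(v^\pm)$ by $w_1(u^\pm)$ changes $\mathcal H$ by $O(\delta|\sigma|a)$. What remains is $(b^\pm)^2$ times a smooth function, so $[\mathcal H]=O(\delta|\sigma|(a+Z))$. Combining these estimates with (7.11),
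$$P\le-(\tfrac12-o(1))\,a|\sigma|-c\sqrt\delta\,|\sigma|Z .$$
By (7.10), this is at most $-(1-o(1))|\sigma\xi|$. This completes the proof of (7.7). ∎

### Proof of Theorem 2

Let $v$ be an entropy solution with $|v|\le\rho$, and put $\delta=C_0\sqrt\rho$. As in [CFK2], we compare with mollified data. Let $v^h$ be the mollification of $v$ in $x$ at scale $h=2^{-n}$.

By Proposition 7.1, $v-v^h=O(h^{1/4})$ in $L^1_{\rm loc}(dt\,dx)$. Summing over $n$ shows that, for almost every $t_0$ and every bounded interval $J$,
$$\|v(t_0)-v^h(t_0)\|_{L^1(J)}=O(h^{1/5}).$$
Fix such a $t_0$ that is also a Lebesgue point. Let $u^h$ be the Glimm–Lax solution with datum $v^h(t_0)$.

This datum has Lipschitz constant $O(\rho/h)$. So a classical solution with Lipschitz constant $O(\rho/h)$ exists on $[0,h]$. It equals $u^h$ by Theorem 1. Consequently, with $M=2C_0$,
$$\operatorname{TV}(u^h(t);I)\le\delta+M|I|/(t+h)\qquad(t\ge0).$$

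Apply Proposition 7.2, rescaled as in the proof of Theorem 1, on successive time steps. Choose the endpoints to be Lebesgue points, so that each step except the last multiplies $t+h$ by a factor between $1+\kappa/(2M)$ and $1+\kappa/M$. A fixed time $t$ is reached in at most $1+C\log(1+t/h)$ steps. Each step multiplies the error by $1+o(1)$. For small $\rho_0$ and almost every $t$, we obtain
$$\|v(t_0+t)-u^h(t)\|_{L^1(J_t)}=O(h^{-1/10}h^{1/5})\to0 .$$

By Theorem GL and lower semicontinuity,
$$\operatorname{TV}(v(t_0+t);I)\le C_0\sqrt\rho+C_0|I|/t .$$
Weak continuity in time extends this to every $t>0$. Letting $t_0\downarrow0$ shows that $v\in\mathcal G(C_0\sqrt\rho,C_0)$.

Undoing the normal form changes only the constants. Uniqueness now follows from Theorem 1, and existence from Theorem GL. ∎

## References

- **[BC]** A. Bressan, R. M. Colombo, Decay of positive waves in nonlinear systems of conservation laws, *Ann. Scuola Norm. Sup. Pisa* 26 (1998).
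- **[BCM]** S. Bianchini, R. M. Colombo, F. Monti, 2×2 systems of conservation laws with $L^\infty$ data, *J. Differential Equations* 249 (2010).
- **[BD]** A. Bressan, C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, *Arch. Ration. Mech. Anal.* 247 (2023).
- **[BG1]** A. Bressan, P. Goatin, Oleinik type estimates and uniqueness for $n\times n$ conservation laws, *J. Differential Equations* 156 (1999).
- **[BG2]** A. Bressan, P. Goatin, Stability of $L^\infty$ solutions of Temple class systems, *Differential Integral Equations* 13 (2000).
- **[BLY]** A. Bressan, T.-P. Liu, T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, *Arch. Ration. Mech. Anal.* 149 (1999).
- **[BMV]** A. Bressan, E. Marconi, G. Vaidya, Uniqueness domains for $L^\infty$ solutions of 2×2 hyperbolic conservation laws, *Arch. Ration. Mech. Anal.* 249 (2025); arXiv:2505.00420.
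- **[Br]** A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford University Press, 2000.
- **[CFK1]** G. Chen, C. Faile, S. G. Krupa, Solutions to conservation laws are Hölder-stable in $L^2$ in the weak-BV setting, arXiv:2507.23645.
- **[CFK2]** J. Cheng, C. Faile, S. G. Krupa, The unique limit of the Glimm–Lax construction for Sobolev data and obstructions to 1-d convex integration, arXiv:2601.01349.
- **[CKV]** G. Chen, S. G. Krupa, A. F. Vasseur, Uniqueness and weak-BV stability for 2×2 conservation laws, *Arch. Ration. Mech. Anal.* 246 (2022).
- **[CVY]** R. M. Chen, A. F. Vasseur, C. Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.
- **[Da]** C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
- **[GG]** P. Goatin, L. Gosse, Decay of positive waves for $n\times n$ hyperbolic systems of balance laws, arXiv:0909.4768.
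- **[GL]** J. Glimm, P. D. Lax, Decay of solutions of systems of nonlinear hyperbolic conservation laws, *Mem. Amer. Math. Soc.* 101 (1970).
- **[GP]** F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, arXiv:1112.2309.
- **[HL]** J. Hu, P. G. LeFloch, $L^1$ continuous dependence property for systems of conservation laws, *Arch. Ration. Mech. Anal.* 151 (2000).
- **[PT]** B. Perthame, A. E. Tzavaras, Kinetic formulation for systems of two conservation laws and elastodynamics, *Arch. Ration. Mech. Anal.* 155 (2000).
- **[Ta]** L. Talamini, Strong traces for solutions of 2×2 nonlinear hyperbolic systems, arXiv:2606.23497.
- **[Wa]** D. H. Wagner, Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions, *J. Differential Equations* 68 (1987).
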